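\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{A dimension-free Bourgain theorem for caloric measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $d\ge1$, the caloric measure of an arbitrary open subset of $\R^d\times\R$ is carried by a set of parabolic Hausdorff dimension at most $d+2-\frac1{200}$. The gap previously obtained by Badger and Genschaw was not explicit, depended on $d$, and came with a regularity hypothesis on the boundary. We regard the domain as a perforated medium at every scale, and attach to it a family of cell problems with unit flux, which resemble those in the unified homogenization of perforated domains. One entropy inequality for the cell functions then covers both transparent and screening boundaries, and replaces Bourgain's alternative. The only geometric input is a Gaussian Poincar\'e inequality.

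\smallskip

\noindent{\bf Mathematics subject classification (MSC 2020)}: 31B15, 35K05, 28A78, 60J65
\end{abstract}

\maketitle

\section{Introduction}

This article is about the size of the set through which heat leaves a domain in space-time. The domain may change with time in an arbitrary way, and nothing is assumed about its boundary. We want to show that the outgoing flux is concentrated on a set whose codimension is bounded below by an absolute constant. Let $\Omega\subset\R^{d+1}=\R^d\times\R$, $d\ge1$, be an open set containing the origin, and let $u$ be its Green function for the heat operator with pole at the origin, extended by zero. The object of study is the measure $\omega$ on $\partial\Omega$ that appears in
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&(\partial_t-\Delta)u=\delta_0-\omega &\quad&\text{in }\R^{d+1},\\
&u=0&\quad&\text{in }\{t<0\}.
\end{aligned}
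\right.
\end{equation}

Here is the precise setting. Let $B$ be the Brownian motion in $\R^d$ with generator $\Delta$ and $B_0=0$. Let $X_s=(B_s,s)$, and let $\zeta$ be the first exit time of $X$ from $\Omega$. The \emph{caloric measure} of $\Omega$ is
\begin{equation}\label{eq:caloric}
\omega(A)=\mathbb P(\zeta<\infty,\ X_\zeta\in A),\qquad A\subset\R^{d+1}.
\end{equation}
Up to a translation and the reflection $t\mapsto-t$, this is the measure that represents solutions of the Dirichlet problem for the heat equation \cite{Doob,BG-cal}; a possible mass at infinity is discarded. Sizes are measured with the parabolic norm $\|(x,t)\|=|x|\vee|t|^{1/2}$. We write $Q_r(z)$ for the corresponding open balls and $\cH^\alpha$ for the Hausdorff measures, so that $\R^{d+1}$ has dimension $d+2$. Let $\beta_d$ be the largest number such that every caloric measure in $\R^{d+1}$ is carried by a set of dimension at most $d+2-\beta_d$.

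Let $\Gamma(x,t)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$ for $t>0$, and $\Gamma=0$ for $t\le0$. Most of our analysis uses only the following property.
\begin{enumerate}
\item[(P1)] $\omega$ is a finite Borel measure on $\{t>0\}$, and $u:=\Gamma-\Gamma*\omega$ is nonnegative everywhere.
\end{enumerate}
Caloric measure satisfies (P1). Indeed, by the strong Markov property, $\Gamma*\omega(\cdot,t)$ is the density of $B_t$ on the event $\{\zeta<t\}$. It is therefore at most $\Gamma(\cdot,t)$ almost everywhere, and then everywhere by lower semicontinuity.

A formal argument shows why a gap should be expected. Let $f_\tau$ be the density obtained by averaging $\omega$ at the parabolic scale $\sqrt\tau$. Since $u$ vanishes on the boundary, \eqref{eq:main} suggests that
\begin{equation}\label{eq:formal}
u\approx\tau f_\tau
\end{equation}
in the mean, at distance $\sqrt\tau$ from a typical boundary point. If $\omega$ has almost full dimension, then $f_\tau$ hardly changes over long ranges of scales. The right side of \eqref{eq:formal} is then proportional to $\tau$, whereas the function $u$ does not depend on $\tau$. So, at each scale, the mean of $u$ must come from a small fraction of the space. The task is to bound this fraction from below independently of $d$.

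For the Laplace equation the problem has a long history. Let $b_d$ be the analogue of $\beta_d$ for harmonic measure in $\R^d$. Jones and Wolff \cite{JW} proved that $b_2=1$. For $d\ge3$, Bourgain \cite{Bourgain} proved that $b_d>0$, and Wolff \cite{Wolff} showed that $b_d<1$. Bishop \cite{Bishop} conjectured that $b_d=1/(d-1)$. Badger and Genschaw \cite{BG-har} made Bourgain's argument quantitative and found $b_d\ge c\,d^{-2d(d-1)}/\log d$; see \cite{ABG} for further refinements. Very recently, two preprints established bounds that do not deteriorate with the dimension, namely $b_d\ge2/3$ in \cite{Gap} and $b_d>1-e^{-2}$ in \cite{Universal}.

Much less is known for the heat equation. Badger and Genschaw \cite{BG-cal} obtained a positive gap in each dimension, for domains in which nearly every point of the essential boundary is regular. Their argument gives no numerical value, its parameters depend strongly on $d$, and they left the size of the gap open. They also proved that $\beta_d\le b_d$. This inequality goes in the wrong direction for transferring the bounds of \cite{Gap,Universal}, because harmonic measure corresponds only to domains that do not move. To our knowledge, no explicit lower bound for $\beta_d$ was available for any $d$, and it was not known whether $\beta_d\to0$ as $d\to\infty$. We prove that
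\[
\beta_d\ge\frac1{200}\qquad\text{for all }d\ge1 .
\]

\medskip

\noindent{\bf Scaling regimes.} The proofs in \cite{Bourgain,BG-cal} rest on an alternative. In each cube, the boundary is either so thin that it has small content, or so thick that it screens the center of the cube. The two cases are estimated separately, with constants that depend on $d$. Similar regimes are familiar for the Dirichlet problem in periodically perforated domains. Small holes are invisible in the limit, and critical holes produce the zeroth order term of Cioranescu and Murat \cite{CM}. Large holes lead to an algebraic law $u^\eps\approx c_*\sigma_\eps^2g$, where $g$ is the source and $\sigma_\eps$ is the screening length. Relation \eqref{eq:formal} is a law of the last type, with $\tau$ in the role of $\sigma_\eps^2$.

Jing \cite{Jing}, building on work of Tartar and Allaire, showed that those regimes need not be separated. He uses one family of rescaled cell problems, in which an essentially unit flux through the hole is balanced by its average over the cell. Testing the original equation and the cell equation against each other gives one identity that contains all the regimes. We take from this the aim of treating all regimes at once, here for an arbitrary boundary. We average with the resolvent of the heat operator, whose scale is a free parameter $\tau$, and the resulting equations resemble his cell problems. The cell function is a probability density $f_\tau$, and the two equations are combined through the quantity
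\begin{equation}\label{eq:F}
\cF(\tau)=\int f_\tau\log\Big(f_\tau+\kappa\,\frac u\tau\Big),\qquad \kappa:=\frac1{400}.
\end{equation}
The first term under the logarithm dominates where the boundary screens, and the second where it is transparent.

Two other known ideas are used. The first is to derive dimension bounds from porosity by averaging entropy increments over scales; see \cite{HS,SSS}. The second is to relate the growth of Gaussian means of $u^2$ to the Gaussian measure of the set where $u$ is positive. It comes from the parabolic frequency function and the parabolic monotonicity formula; see \cite{Poon,CK}.

Section \ref{sec:main} contains the basic estimates and the two main theorems. The cell problems are introduced and studied in section \ref{sec:cell}. Assuming that the dimension of $\omega$ is too large, we show in section \ref{sec:unified} that the set where $u\gtrsim\tau f_\tau$ is small, and in section \ref{sec:voids} that it is not. The theorems are deduced in section \ref{sec:proofs}. The Appendix contains the Gaussian Poincar\'e inequality and elementary bounds for heat potentials.

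\medskip

\noindent{\bf Notations.} Points of $\R^{d+1}$ are written $z=(x,t)$ and $z'=(x',t')$. The operators $\nabla$ and $\Delta$ act in $x$ only. Unmarked integrals are Lebesgue integrals over $\R^{d+1}$, and $|\nu|$ is the total mass of a measure $\nu$. The standard Gaussian measure on $\R^d$ is $\gamma$. For a density $p$ we put $p(A)=\int_Ap$. For probability densities $p,q$ we put
\[
\Ent(p)=\int p\log p,\qquad \Ent(p\,|\,q)=\int\Big(p\log\frac pq-p+q\Big).
\]
The last integrand is nonnegative, and it is at least $\theta p-(e^\theta-1)q$ for each $\theta\in\R$. Hence
\begin{equation}\label{eq:young}
\theta\,p(A)\le\Ent(p\,|\,q)+(e^\theta-1)\,q(A)
\end{equation}
for every Borel set $A$. The average over scales of a quantity $\phi(\tau)$ is denoted by
\[
\langle\phi(\tau)\rangle_\eta=\frac1{|\log\eta|}\int_\eta^1\phi(\tau)\frac{d\tau}\tau,\qquad0<\eta<1 .
\]
The number $\kappa=1/400$ is fixed throughout.

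\section{Preliminaries and the main results}\label{sec:main}

For $s,\tau>0$ we define the averaging operators
\[
P_s\phi(x,t)=\int_{\R^d}\phi(x+\sqrt{2s}\,\xi,\,t-s)\,d\gamma(\xi),\qquad
R_\tau\phi=\int_0^\infty e^{-\theta}P_{\theta\tau}\phi\,d\theta ,
\]
and we set $P_0=I$. The operators $P_s$ form a semigroup. The resolvent $R_\tau=(I+\tau(\partial_t-\Delta))^{-1}$ is the convolution with the probability density $\tau^{-1}e^{-t/\tau}\Gamma(x,t)$, and in this form it also acts on measures. Its adjoint $R_\tau^*$ is the convolution with the reflected density. All these operators commute. The first lemma gives a flux identity and an energy estimate.

\begin{lemma}\label{lem:basic}
Assume {\upshape(P1)}, and let $z=(x,t)$ with $t>0$.
\begin{enumerate}
\item For $0<s<t$ we have
\begin{equation}\label{eq:flux}
P_su(z)=u(z)+\int_{\{t-t'\le s\}}\Gamma(z-z')\,d\omega(z').
\end{equation}
Moreover, for every $\tau>0$,
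\begin{equation}\label{eq:fluxR}
R_\tau u\le u+\tau R_\tau\omega\qquad\text{in }\R^{d+1}.
\end{equation}
\item The function $W(s)=P_s(u^2)(z)$ is nondecreasing on $(0,t)$. For a.e.\ $s\in(0,t)$, the function $\phi_s(\xi)=u(x+\sqrt{2s}\,\xi,t-s)$ belongs to $H^1(\gamma)$, and
\begin{equation}\label{eq:energy}
\int\phi_s^2\,d\gamma=W(s),\qquad\int|\nabla\phi_s|^2\,d\gamma\le sW'(s).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By the semigroup property of the heat kernel, $P_s[\Gamma(\cdot-z')](z)$ equals $\Gamma(z-z')$ if $t-t'>s$, and it equals zero otherwise. This gives \eqref{eq:flux}. For $s\ge t$ we have $P_su(z)=0$, so the inequality ``$\le$'' in \eqref{eq:flux} holds for all $s>0$. Integrating it against $\tau^{-1}e^{-s/\tau}ds$ gives \eqref{eq:fluxR} for $t>0$. For $t\le0$ both sides vanish.

By \eqref{eq:flux} and Jensen's inequality, $u^2\le P_h(u^2)$ in $\{t>h\}$. Hence $W$ is nondecreasing. Next, $u$ is bounded in $\{t>t_0\}$ for each $t_0>0$, and $(\Delta-\partial_t)u=\omega\ge0$ in $\{t>0\}$. Let $u_j$ be standard space-time mollifications of $u$. On each compact subinterval of $(0,t)$ and for large $j$,
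\[
\frac{d}{ds}P_s(u_j^2)(z)=P_s\big((\Delta-\partial_t)u_j^2\big)(z)\ge2P_s(|\nabla u_j|^2)(z).
\]
Since $u_j\to u$ boundedly and a.e., we have $P_s(u_j^2)(z)\to W(s)$ for all $s$ outside a null set. For $s_1<s_2$ outside that set, weak lower semicontinuity shows that $\nabla u$ exists in the corresponding strip and that
\[
2\int_{s_1}^{s_2}P_s(|\nabla u|^2)(z)\,ds\le W(s_2)-W(s_1).
\]
Now differentiate, and use $\int|\nabla\phi_s|^2d\gamma=2sP_s(|\nabla u|^2)(z)$.
\end{proof}

\subsection{The dimension of caloric measure}

Our first theorem is the bound announced in the Introduction.

\begin{theorem}\label{thm:caloric}
Let $d\ge1$, let $\Omega\subset\R^{d+1}$ be any open set containing the origin, and let $\omega$ be its caloric measure \eqref{eq:caloric}. Then
\begin{equation}\label{eq:density}
\limsup_{r\to0}\frac{\omega(Q_r(z))}{r^{\,d+2-1/200}}=\infty
\end{equation}
for $\omega$-a.e.\ $z$. Consequently, $\omega$ is carried by a Borel set $F$ with $\cH^{d+2-1/200}(F)=0$, and $\beta_d\ge1/200$.
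\end{theorem}

\begin{remark}
Compared with \cite[Theorem 1.1(ii)]{BG-cal}, the gap is explicit, it is the same in all dimensions, and no hypothesis on regular points is needed. We do not claim that $1/200$ is close to optimal, and the exact value of $\beta_d$ remains unknown. For harmonic measure, the bounds of \cite{Gap,Universal} are much better than the one obtained from Theorem \ref{thm:caloric} and $\beta_d\le b_d$.
\end{remark}

\subsection{General absorption}

Assumption (P1) also allows partial absorption. It holds, with the same proof, when $\zeta$ in \eqref{eq:caloric} is any positive stopping time. The second theorem covers all these cases.

\begin{theorem}\label{thm:general}
Assume {\upshape(P1)}. Then for $\omega$-a.e.\ $z$, either $u(z)>0$ or \eqref{eq:density} holds.
\end{theorem}

\begin{remark}
The first possibility cannot be omitted. For a constant $\mu_*>0$, the function $u=e^{-\mu_*t}\Gamma$ solves the heat equation with the Cioranescu--Murat term $\mu_*u$. It satisfies (P1) with $\omega=\mu_*u\,dx\,dt$, which has full dimension. Thus the theorem says that absorption can be spread over a set of almost full dimension only where the solution does not vanish.
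\end{remark}

\section{Analysis of the space-time cell problems}\label{sec:cell}

Theorem \ref{thm:general} is proved by contradiction. In this section and the next two, we assume (P1) together with the following.
\begin{enumerate}
\item[(P2)] There are a compact set $E\subset\R^d\times[3,4]$ with $\omega(E)>0$ and a constant $K$ such that
\[
u(z)=0\quad\text{and}\quad\omega(Q_r(z))\le Kr^{d+2-2\kappa}\qquad\text{for all }z\in E,\ r>0 .
\]
\end{enumerate}
We divide $u$ and $\omega$ by $\omega(E)$ and keep the same notation. Lemma \ref{lem:basic} is not affected, and $u$ remains bounded in $\{t\ge1\}$. We can then write
\[
\omega=\mu+\nu,\qquad\mu=\omega|_E,\qquad|\mu|=1,\qquad\nu(E)=0 .
\]
The constants $c,C>0$ below may depend on $d$, $\omega$, $E$ and $K$, but not on the scales. They disappear when we average over scales, and this is why the final result is independent of $d$.

\subsection{The cell problems}

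For $\tau>0$, define the probability densities
\[
f_\tau=R_\tau^*\mu,\qquad g_\tau=R_\tau\mu,\qquad m_\tau=R_\tau f_\tau=R_\tau^*g_\tau .
\]
The first two solve the backward and the forward cell problems
\begin{equation}\label{eq:cell}
(-\partial_t-\Delta)(\tau f_\tau)=\mu-f_\tau,\qquad(\partial_t-\Delta)(\tau g_\tau)=\mu-g_\tau .
\end{equation}
In each of them, the right side is a unit flux on the boundary minus its average at scale $\sqrt\tau$. Both are needed because the heat operator is not symmetric, and $m_\tau$ will serve to compare them. Different scales are linked by the resolvent identity
\begin{equation}\label{eq:resolvent}
f_\tau=\frac\sigma\tau f_\sigma+\Big(1-\frac\sigma\tau\Big)R_\tau^*f_\sigma,\qquad R_\tau^*f_\sigma=R_\sigma^*f_\tau,\qquad0<\sigma<\tau .
\end{equation}
The same identity holds for $g$, with $R$ in place of $R^*$.

\begin{lemma}\label{lem:bounds}
Assume {\upshape(P1)} and {\upshape(P2)}, and let $0<\tau\le1$. The integrals defining $\Ent(f_\tau)$, $\Ent(g_\tau)$ and $\cF(\tau)$ converge absolutely, and each of them lies between $-C$ and $\kappa|\log\tau|+C$. Moreover,
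\begin{equation}\label{eq:weak}
\mu(\{g_\tau\le\lambda\})\le C\lambda\qquad\text{for all }\lambda>0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:potential}, we have $f_\tau,g_\tau\le C\tau^{-\kappa}$ everywhere, and $R_\tau\omega\le C\tau^{-\kappa}$ on $E$. Since $u=0$ on $E$, \eqref{eq:fluxR} gives
\begin{equation}\label{eq:umean}
\int uf_\tau=\int R_\tau u\,d\mu\le C\tau^{1-\kappa}.
\end{equation}
So the positive parts of the three integrands are integrable, and the upper bounds follow from Jensen's inequality. For the lower bounds, let $p=ce^{-|z|}$ be a probability density, where $|z|$ is the Euclidean norm. Then $f_\tau\log f_\tau\ge f_\tau\log p+f_\tau-p$, and $\int|z|f_\tau\le C$. This controls the negative part and gives $\cF(\tau)\ge\Ent(f_\tau)\ge-C$. The same argument applies to $g_\tau$.

To prove \eqref{eq:weak}, let $\mu'$ be the restriction of $\mu$ to $\{g_\tau\le\lambda\}$. Let $\mu'_j$ be its mollifications and $h_j=R_\tau\mu_j'$. Then $h_j$ is a Schwartz function with $h_j+\tau(\partial_t-\Delta)h_j=\mu_j'$. At least half of its mass lies in a bounded set that does not depend on $j$, $\lambda$ or $\tau\le1$. Testing the equation with $h_j$ and using the Cauchy--Schwarz inequality, we get
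\[
\int h_j\mu_j'=\int h_j^2+\tau\int|\nabla h_j|^2\ge c|\mu'|^2 .
\]
The function $R_\tau\mu'$ is continuous by Lemma \ref{lem:potential}, so the left side tends to $\int R_\tau\mu'\,d\mu'$. This is at most $\int g_\tau\,d\mu'\le\lambda|\mu'|$, and \eqref{eq:weak} follows.
\end{proof}

\subsection{The small scale behavior of the cell functions}

We now show that the backward and forward cell functions are close to each other at most scales.

\begin{lemma}\label{lem:symmetry}
Assume {\upshape(P1)} and {\upshape(P2)}. Then
\[
\limsup_{\eta\to0}\big\langle\Ent(f_\tau\,|\,m_\tau)\big\rangle_\eta\le\kappa,\qquad
\limsup_{\eta\to0}\big\langle\Ent(g_\tau\,|\,m_\tau)\big\rangle_\eta\le\kappa .
\]
\end{lemma}

\begin{proof}
Let $0<\sigma<\tau\le1$. By \eqref{eq:resolvent}, both $f_\sigma$ and $R_\sigma^*f_\tau$ are bounded by multiples of $f_\tau$, so they are integrable against $\log f_\tau$. The same identity gives
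\[
f_\sigma-f_\tau=\frac{\tau-\sigma}\sigma\,(f_\tau-R_\sigma^*f_\tau).
\]
We use $\Ent(f_\sigma\,|\,f_\tau)\ge0$, then duality, and then Jensen's inequality $R_\sigma\log f_\tau\le\log R_\sigma f_\tau$. This yields
\begin{align*}
\Ent(f_\sigma)-\Ent(f_\tau)&\ge\int(f_\sigma-f_\tau)\log f_\tau
=\frac{\tau-\sigma}\sigma\int f_\tau\,(\log f_\tau-R_\sigma\log f_\tau)\\
&\ge\frac{\tau-\sigma}\sigma\,\Ent(f_\tau\,|\,R_\sigma f_\tau).
\end{align*}
In particular, $\Ent(f_\tau)$ is nonincreasing in $\tau$. As $\sigma\uparrow\tau$, we have $R_\sigma f_\tau\to m_\tau$ pointwise. By Fatou's lemma,
\[
\Ent(f_\tau\,|\,m_\tau)\le-\tau\frac d{d\tau}\Ent(f_\tau)\qquad\text{for a.e. }\tau .
\]
Integrating and using monotonicity and Lemma \ref{lem:bounds}, we obtain
\[
\int_\eta^1\Ent(f_\tau\,|\,m_\tau)\frac{d\tau}\tau\le\Ent(f_\eta)-\Ent(f_1)\le\kappa|\log\eta|+C .
\]
For $g_\tau$, exchange the roles of $R$ and $R^*$.
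\end{proof}

\section{A unified estimate for all regimes}\label{sec:unified}

The precise version of the set where $u\gtrsim\tau f_\tau$ is defined with the forward cell function. We call
\begin{equation}\label{eq:void}
A_\tau=\Big\{u>\frac{\tau g_\tau}{60000}\Big\}
\end{equation}
the \emph{void} at scale $\tau$. It consists of the points that are not strongly screened by the boundary. The goal of this section is the following bound.

\begin{lemma}\label{lem:upper}
Assume {\upshape(P1)} and {\upshape(P2)}. Then $\displaystyle\limsup_{\eta\to0}\langle f_\tau(A_\tau)\rangle_\eta\le0.08$.
\end{lemma}

The method is to test the cell equation, in the form \eqref{eq:resolvent}, with $\log(f_\tau+\kappa u/\tau)$, and then to insert the equation of $u$, in the form \eqref{eq:fluxR}. The resulting inequality shows that $\cF$ decreases by roughly the mass of the void when the scale is multiplied by a large fixed factor.

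\begin{proof}
Fix $k=e^{21}$. For $0<\tau\le1$, set
\[
f=f_{\tau/k},\qquad v=\kappa\,\frac u\tau,\qquad S=\frac1kI+\Big(1-\frac1k\Big)R_\tau ,
\]
and
\begin{equation}\label{eq:M}
M=Sf_\tau+\kappa R_\tau\omega=\Big(1-\frac1k\Big)m_\tau+\frac1kf_\tau+\kappa g_\tau+\kappa R_\tau\nu .
\end{equation}
Below, $o(1)$ denotes bounded functions of $\tau$ that tend to zero as $\tau\to0$. Their averages $\langle\cdot\rangle_\eta$ tend to zero with $\eta$.

\smallskip
\noindent{\itshape Step 1: Combining the two equations.}
By \eqref{eq:resolvent} we have $f_\tau=S^*f$, and by \eqref{eq:fluxR} we have $Sv\le v+\kappa R_\tau\omega$. Since $S$ is an averaging operator, Jensen's inequality gives
\[
\cF(\tau)=\int f\,S\log(f_\tau+v)\le\int f\log(Sf_\tau+Sv)\le\int f\log(M+v).
\]
The last integral is finite, because $f$ is bounded, $M$ is integrable and \eqref{eq:umean} holds. On the other hand, $\cF(\tau/k)=\int f\log(f+kv)$. Therefore
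\begin{equation}\label{eq:key}
\cF(\tau/k)-\cF(\tau)\ge\int J,\qquad J:=f\log\frac{f+kv}{M+v}.
\end{equation}
Here $J=0$ where $f=0$. Note that $M\ge f/k^2$, so $M>0$ wherever $f>0$.

\smallskip
\noindent{\itshape Step 2: Pointwise bounds.}
Let $V=\{(k-e)v\ge eM\}$. We claim that
\begin{equation}\label{eq:J}
J\ge f-M+M\one_V\qquad\text{and}\qquad J\ge-\sqrt{fM}.
\end{equation}
We may assume that $f>0$. The quotient in $J$ is at least $(f/M)\wedge k$. So either $J\ge f\log k\ge f$, or $J\ge f\log(f/M)$. Since $\log y\le y-1$ and $\log y\le\sqrt y$, in both cases $J\ge f-M$ and $J\ge-\sqrt{fM}$. On $V$ the quotient is at least $e$, so $J\ge f$ there. This proves \eqref{eq:J}.

\smallskip
\noindent{\itshape Step 3: Localization near $E$.}
Let $O$ be the set of points at parabolic distance less than $\tau^{1/4}$ from $E$. The kernel of $R_\tau$ is the parabolic dilation of a fixed probability density by the factor $\sqrt\tau$. Hence $f(O^c)=o(1)$ and $m_\tau(O^c)=o(1)$. Since $E$ is closed and $\nu(E)=0$, we also have
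\[
\int_OR_\tau\nu\le\nu\big(\{\operatorname{dist}(\cdot,E)<2\tau^{1/4}\}\big)+o(1)=o(1).
\]
Thus $M(O)\le1+\kappa+o(1)$, while $\int M\le C$. We use the first bound in \eqref{eq:J} on $O$. On $O^c$ we use the second one, together with the Cauchy--Schwarz inequality. Then \eqref{eq:key} gives
\[
\cF(\tau/k)-\cF(\tau)\ge M(V\cap O)-\kappa-o(1).
\]
Since $M\ge(1-1/k)m_\tau$, it follows that
\begin{equation}\label{eq:V}
m_\tau(V\cap O)\le\cF(\tau/k)-\cF(\tau)+\kappa+\frac1k+o(1).
\end{equation}

\smallskip
\noindent{\itshape Step 4: The rest of the void.}
Let $Z=(A_\tau\cap O)\setminus V$. On $Z$ we have
\[
g_\tau<\frac{60000}\kappa\,v<\frac{2.4\cdot10^7\,e}{k-e}\,M\le\frac M{11},
\]
because $k>10^9$. By \eqref{eq:M}, this implies $10\,g_\tau(Z)\le m_\tau(Z)+1/k+o(1)$. Inequality \eqref{eq:young} with $\theta=-1$ reads
\[
(1-e^{-1})\,m_\tau(Z)\le\Ent(g_\tau\,|\,m_\tau)+g_\tau(Z).
\]
As $1-e^{-1}-\frac1{10}>\frac12$, we deduce that
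\begin{equation}\label{eq:Z}
m_\tau(Z)\le2\,\Ent(g_\tau\,|\,m_\tau)+\frac1k+o(1).
\end{equation}

\smallskip
\noindent{\itshape Step 5: Averaging over scales.}
By Lemma \ref{lem:bounds},
\[
\int_\eta^1\big(\cF(\tau/k)-\cF(\tau)\big)\frac{d\tau}\tau
=\int_{\eta/k}^\eta\cF(\tau)\frac{d\tau}\tau-\int_{1/k}^1\cF(\tau)\frac{d\tau}\tau\le21\kappa|\log\eta|+C .
\]
We have $A_\tau\subset(V\cap O)\cup Z\cup O^c$. So \eqref{eq:V}, \eqref{eq:Z} and Lemma \ref{lem:symmetry} give
\[
\limsup_{\eta\to0}\langle m_\tau(A_\tau)\rangle_\eta\le21\kappa+\kappa+2\kappa+\frac2k<0.061 .
\]
Finally, \eqref{eq:young} with $\theta=1/4$ gives $f_\tau(A_\tau)\le4\,\Ent(f_\tau\,|\,m_\tau)+1.14\,m_\tau(A_\tau)$. By Lemma \ref{lem:symmetry}, the upper limit in the statement is at most $0.01+1.14\cdot0.061<0.08$.
\end{proof}

\section{On the size of the voids}\label{sec:voids}

We now bound the same average from below.

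\begin{lemma}\label{lem:lower}
Assume {\upshape(P1)} and {\upshape(P2)}. Then $\displaystyle\liminf_{\eta\to0}\langle f_\tau(A_\tau)\rangle_\eta\ge0.095$.
\end{lemma}

The flux identity prevents $u$ from vanishing faster than quadratically at typical points of $E$. By the energy estimate, the Gaussian Rayleigh quotient of $u$ is then at most $2$ on average. The Poincar\'e inequality of the Appendix turns this into a lower bound for the measure of the set where $u$ is not small.

\begin{proof}
Put $N=2.9$, and let $C_0\ge1$ be an upper bound for $u^2$ in $\{t\ge1\}$. In the first three steps, $z=(x,t)\in E$ is fixed. We set $W(s)=P_s(u^2)(z)$ for $0<s\le2$, and $W(s)=C_0$ for $s>2$. By Lemma \ref{lem:basic}, $W$ is nondecreasing on $(0,\infty)$.

\smallskip
\noindent{\itshape Step 1: The forward cell function is controlled by $W$.}
We claim that
\begin{equation}\label{eq:gW}
P_s\big[(\tau g_\tau)^2\big](z)\le\int_0^\infty e^{-\theta}\,W(s+\theta\tau)\,d\theta,\qquad0\le s\le1,\quad\tau>0 .
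\end{equation}
Let $y$ be a point with time coordinate $t_y\in[2,4]$. Then $t_y-t'\le1$ for all $z'\in E$. By \eqref{eq:flux} and $\mu\le\omega$,
\[
\tau g_\tau(y)=\int_0^\infty e^{-\theta}\int_{\{t_y-t'\le(\theta\tau)\wedge1\}}\Gamma(y-z')\,d\mu(z')\,d\theta
\le\int_0^\infty e^{-\theta}P_{(\theta\tau)\wedge1}u(y)\,d\theta .
\]
We square this, use Jensen's inequality and apply $P_s$. Since $W$ is nondecreasing, \eqref{eq:gW} follows.

\smallskip
\noindent{\itshape Step 2: Selection of scales.}
We use the rising sun construction of F.~Riesz. Define
\[
\Psi(s)=\sup_{s'\ge s}\,(s')^{-N}W(s'),\qquad s>0 .
\]
This function is positive, finite and nonincreasing. On the other hand, $s^N\Psi(s)=\sup_{\lambda\ge1}\lambda^{-N}W(\lambda s)$ is nondecreasing. Hence $\log\Psi$ is a Lipschitz function of $\log s$, and
\[
D(s):=-\frac{s\Psi'(s)}{\Psi(s)}\in[0,N]
\]
is defined for a.e.\ $s$. We have $\Psi(1)\le C_0$. Also,
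\[
W(\theta\eta)\le W((1+\theta)\eta)\le(1+\theta)^3\eta^N\Psi(\eta).
\]
So \eqref{eq:gW} with $s=0$ and $\tau=\eta$ gives $\eta^2g_\eta(z)^2\le16\,\eta^N\Psi(\eta)$. Therefore
\begin{equation}\label{eq:D}
\int_\eta^1D(s)\frac{ds}s=\log\frac{\Psi(\eta)}{\Psi(1)}\ge0.9\,|\log\eta|+2\log g_\eta(z)-\log(16C_0).
\end{equation}

\smallskip
\noindent{\itshape Step 3: The void at one scale.}
We claim that, for a.e.\ $s\in(0,1)$,
\begin{equation}\label{eq:onescale}
P_s\one_{A_\tau}(z)\ge\frac{D(s)}8-0.007\qquad\text{for all }0<\tau\le10s .
\end{equation}
We may assume that $W$ and $\Psi$ are differentiable at $s$, that \eqref{eq:energy} holds, and that $D(s)>0$. Then $\Psi(s)=s^{-N}W(s)$. Otherwise, by the continuity of $W$ at $s$, the function $\Psi$ would be constant near $s$. In particular, $W(s)>0$. The nonnegative function $s'\mapsto\Psi(s')-(s')^{-N}W(s')$ vanishes at $s$, and so does its derivative. We obtain
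\begin{equation}\label{eq:contact}
\frac{sW'(s)}{W(s)}=N-D(s),\qquad W(s')\le\Big(\frac{s'}s\Big)^3W(s)\quad\text{for }s'\ge s .
\end{equation}

Let $\psi=\big(\phi_s-\frac1{60}\sqrt{W(s)}\big)_+$, with $\phi_s$ as in Lemma \ref{lem:basic}, and let $p=\gamma(\{\psi>0\})$. By the triangle inequality,
\[
\Big(\frac{59}{60}\Big)^2W(s)\le\int\psi^2\,d\gamma\le W(s).
\]
Note that $3(59/60)^2>N$. So \eqref{eq:contact}, \eqref{eq:energy} and Theorem \ref{thm:poincare} give
\[
(N-D(s))\,W(s)\ge\int|\nabla\psi|^2\,d\gamma\ge(3-8p)\int\psi^2\,d\gamma\ge(N-8p)\,W(s).
\]
Thus $p\ge D(s)/8$. Next, by \eqref{eq:gW} and \eqref{eq:contact}, for $\tau\le10s$ we have
\[
P_s\big[(\tau g_\tau)^2\big](z)\le W(s)\int_0^\infty e^{-\theta}(1+10\theta)^3\,d\theta=6631\,W(s).
\]
Consider the Gaussian measure that defines $P_s$ at $z$. By Chebyshev's inequality, it gives mass at most $0.007$ to the set $\{\tau g_\tau>1000\sqrt{W(s)}\}$. It gives mass $p$ to the set $\{u>\frac1{60}\sqrt{W(s)}\}$. A point that lies in the second set and not in the first belongs to $A_\tau$. This proves \eqref{eq:onescale}.

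\smallskip
\noindent{\itshape Step 4: Averaging over scales.}
By the definition of $f_\tau$,
\begin{equation}\label{eq:fA}
f_\tau(A_\tau)=\int_0^\infty e^{-\theta}\int_EP_{\theta\tau}\one_{A_\tau}(z)\,d\mu(z)\,d\theta .
\end{equation}
Fix a small $\lambda>0$. Let $\theta\ge1/10$, and let $z\in E$ satisfy $g_\eta(z)>\lambda$. We substitute $s=\theta\tau$, and use \eqref{eq:onescale} and \eqref{eq:D} to get
\begin{align*}
\int_\eta^1P_{\theta\tau}\one_{A_\tau}(z)\frac{d\tau}\tau
&\ge\int_\eta^1P_s\one_{A_{s/\theta}}(z)\frac{ds}s-|\log\theta|\\
&\ge\Big(\frac{0.9}8-0.007\Big)|\log\eta|-|\log\lambda|-|\log\theta|-C .
\end{align*}
By \eqref{eq:weak}, such points $z$ have $\mu$-measure at least $1-C\lambda$. All other pairs $(\theta,z)$ contribute nonnegative amounts to \eqref{eq:fA}. Hence
\[
\liminf_{\eta\to0}\langle f_\tau(A_\tau)\rangle_\eta\ge0.1055\,e^{-1/10}(1-C\lambda).
\]
It remains to let $\lambda\to0$, since $0.1055\,e^{-1/10}>0.095$.
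\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Let $F$ be the set of points where \eqref{eq:density} holds. Since $\omega$ is finite and $2\kappa=1/200$, the complement of $F$ is the union over $K\in\mathbb N$ of the closed sets
\[
E_K=\big\{z:\ \omega(Q_r(z))\le Kr^{d+2-2\kappa}\ \text{ for all }r>0\big\}.
\]

\begin{proof}[Proof of Theorem \ref{thm:general}]
If the theorem fails, then $E_K\cap\{u=0\}$ has positive $\omega$-measure for some $K$. Countably many strips $\R^d\times[3\lambda^2,4\lambda^2]$, $\lambda>0$, cover $\{t>0\}$. So this set has a compact subset $E$ of positive measure inside one such strip. Assumption (P1) is preserved when $\omega$ is pushed forward by a parabolic dilation, and we may therefore take $\lambda=1$, at the cost of changing $K$. Then (P2) holds, and Lemma \ref{lem:lower} contradicts Lemma \ref{lem:upper}.
\end{proof}

Caloric measure can charge boundary points at which $u>0$. This happens, for example, on the top of a cylinder. The next proof shows that \eqref{eq:density} holds at almost all such points as well, and for this reason no regularity of $\partial\Omega$ is needed.

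\begin{proof}[Proof of Theorem \ref{thm:caloric}]
Suppose that $\omega(E_K)>0$ for some $K$. Choose a compact set $E\subset E_K\cap\partial\Omega$ with $\omega(E)>0$, and let
\[
h(y)=\int_E\Gamma(z-y)\,d\omega(z).
\]
By Lemma \ref{lem:potential}, $h$ is bounded and continuous on $\R^{d+1}$. It solves $(\partial_t+\Delta)h=0$ in $\Omega$, and it vanishes in $\{t\ge t_1\}$ for some $t_1>0$. We apply It\^o's formula up to the exit times from an exhaustion of $\Omega$, and pass to the limit by continuity and bounded convergence. This gives
\[
h(0)=\mathbb E\,h(X_{\zeta\wedge t_1})=\int h\,d\omega .
\]
By Fubini's theorem, $\int_Eu\,d\omega=h(0)-\int h\,d\omega=0$. Thus $u=0$ at $\omega$-a.e.\ point of $E$, while \eqref{eq:density} fails on $E$. This contradicts Theorem \ref{thm:general}. Hence $\omega$ is carried by $F$.

Let $\alpha=d+2-1/200$ and $\Lambda,\delta>0$. Each point $z\in F$ is the center of a ball $Q_r(z)$ with $r<\delta$ and $\omega(Q_r(z))>\Lambda r^\alpha$. By the Vitali covering lemma, there are disjoint balls $Q_{r_i}(z_i)$ of this kind such that the balls $Q_{5r_i}(z_i)$ cover $F$. Then $\sum_i r_i^\alpha\le|\omega|/\Lambda$. Letting $\delta\to0$ and $\Lambda\to\infty$, we conclude that $\cH^\alpha(F)=0$.
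\end{proof}

\appendix

\section{Some auxiliary lemmas}

\subsection{A Gaussian Poincar\'e inequality}

We need an inequality for functions that vanish on a set of large Gaussian measure. It follows from Ehrhard's symmetrization theorem \cite{Ehrhard} (see also \cite{CarlenKerce}), which we use in the following form. \emph{Let $\psi\in H^1(\gamma)$, let $\gamma_1$ be the standard Gaussian measure on $\R$, and let $\psi^*$ be the nondecreasing function on $(\R,\gamma_1)$ with the same distribution as $\psi$. Then $\psi^*\in H^1(\gamma_1)$ and}
\[
\int_\R|(\psi^*)'|^2\,d\gamma_1\le\int_{\R^d}|\nabla\psi|^2\,d\gamma .
\]
The theorem is often stated for Lipschitz functions. It extends to $H^1(\gamma)$ by density, because the rearrangement is a contraction in $L^2$.

\begin{theorem}\label{thm:poincare}
Let $d\ge1$, let $\psi\in H^1(\gamma)$ be nonnegative, and let $p=\gamma(\{\psi>0\})$. Then
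\[
\int|\nabla\psi|^2\,d\gamma\ge(3-8p)\int\psi^2\,d\gamma .
\]
\end{theorem}

\begin{proof}
We may assume that $0<p<3/8$. Then $p=T(a)$ for some $a>0$, where $T(a)=\gamma_1((a,\infty))$. The function $\psi^*$ vanishes on $(-\infty,a]$, so it is a limit in $H^1(\gamma_1)$ of functions $\varphi\in C_c^\infty(a,\infty)$. It suffices to prove the inequality for such $\varphi$.

For $\xi>a$, put $y=\xi-a$ and $h(\xi)=y\,e^{ay/3}$. A direct computation gives
\[
\frac{\xi h'-h''}h=1+\frac{2a^2}9+\frac a3\Big(y+\frac1y\Big)\ge1+\frac{2a}3+\frac{2a^2}9=:\Lambda(a).
\]
Since $(\varphi')^2\ge h'\,(\varphi^2/h)'$, an integration by parts yields
\[
\int(\varphi')^2\,d\gamma_1\ge\int\frac{\xi h'-h''}h\,\varphi^2\,d\gamma_1\ge\Lambda(a)\int\varphi^2\,d\gamma_1 .
\]

It remains to check that $\Lambda(a)+8T(a)\ge3$. The function $T$ is convex on $[0,\infty)$, with $T(4/3)=0.09121\ldots$ and $T'(4/3)=-0.16401\ldots$. Its tangent line at $4/3$ gives $8T(a)\ge2.479-1.313\,a$ for $a\ge0$. Hence
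\[
\Lambda(a)+8T(a)-3\ge\frac29a^2-0.647\,a+0.479 .
\]
The right side is positive, since $0.647^2<0.42<\frac89\cdot0.479$.
\end{proof}

\subsection{Heat potentials}

The constants in this subsection depend on $d$.

\begin{lemma}\label{lem:potential}
Let $\omega$ be a finite Borel measure on $\R^{d+1}$. Let $E$ be a compact set such that $\omega(Q_r(z))\le Kr^{d+2-2\kappa}$ for all $z\in E$ and $r>0$, and let $\mu'\le\omega|_E$ be a nonnegative measure. Then, for every $\tau>0$,
\[
R_\tau\omega\le CK\tau^{-\kappa}\quad\text{on }E,\qquad R_\tau\mu',\ R_\tau^*\mu'\le CK\tau^{-\kappa}\quad\text{on }\R^{d+1}.
\]
Moreover, the functions $R_\tau\mu'$, $R_\tau^*\mu'$ and $y\mapsto\int\Gamma(z-y)\,d\mu'(z)$ are bounded and continuous.
\end{lemma}

\begin{proof}
We have $\Gamma(z)\le C\|z\|^{-d}$. For $t>0$ we also have $t^{-2}\Gamma(z)\le C\|z\|^{-d-4}$ and $e^{-t/\tau}\le2\tau^2t^{-2}$. Thus
\[
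e^{-t/\tau}\Gamma(z)\le C\big(\|z\|^{-d}\wedge\tau^2\|z\|^{-d-4}\big).
\]
Summing over the dyadic annuli around a point $z\in E$, we find
\[
\tau R_\tau\omega(z)\le CK\sum_{r\in2^{\mathbb Z}}r^{2-2\kappa}\big(1\wedge\tau^2r^{-4}\big)\le CK\tau^{1-\kappa}.
\]
A ball that meets $E$ is contained in a ball of twice the radius centered on $E$. Hence $\mu'(Q_r(y))\le2^{d+2}Kr^{d+2-2\kappa}$ for every $y\in\R^{d+1}$, and the same summation bounds $R_\tau\mu'$ and $R_\tau^*\mu'$ everywhere.

Finally, the three kernels are continuous away from the origin, and each is bounded by a multiple of $\|z\|^{-d}$. Also,
\[
\sup_y\int_{Q_\delta(y)}\|z-y\|^{-d}\,d\mu'(z)\le CK\delta^{2-2\kappa}.
\]
Cutting off the kernels continuously inside $Q_\delta(0)$ and letting $\delta\to0$, we see that the three potentials are uniform limits of bounded continuous functions.
\end{proof}

\end{document}
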